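\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\numberwithin{equation}{section}

\begin{document}

\title[Gaussian rigidity of stationary waves]
{Gaussian rigidity of stationary waves\\ and the critical points of a random plane wave}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
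Berry's random plane wave is a stationary Gaussian solution of the Helmholtz equation which is expected to describe chaotic eigenfunctions. We show that its Gaussian nature is forced by the equation, up to a part of zero entropy. Namely, every ergodic stationary solution of finite variance on $\R^d$, $d\ge2$, is the independent sum of a Gaussian field and a solution whose entropy per unit of boundary area vanishes. This gives characterisations of the random plane wave that involve no independence assumption. We then prove that all ergodic couplings of random plane waves are Gaussian, and that every non-constant observable which respects Euclidean motions determines the wave up to sign. In particular, the critical points outside an arbitrary bounded set determine the whole wave up to sign.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Stationary waves}

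Let $d\ge 2$, let $S\subset\R^d$ be the unit sphere, and let $\sigma$ be the uniform probability measure on $S$. The {\em random plane wave} $\Psi$ is the centred Gaussian field on $\R^d$ with covariance
$$
\E[\Psi(x)\Psi(y)]=\psi(x-y),\qquad \psi(x)=\int_S e^{ik\cdot x}\,d\sigma(k).
$$
In the plane $\psi(x)=J_0(|x|)$. Berry \cite{Berry} proposed $\Psi$ as the local model for high energy eigenfunctions of chaotic systems.

A precise form of this prediction was given by Ab\'ert, Bergeron and Le Masson \cite{ABL} and by Ingremeau \cite{Ingremeau}. Let $\cM$ be a closed Riemannian manifold of dimension $d$, and let $\phi_j$ be real eigenfunctions of mean square one, with $\Delta\phi_j+t_j^2\phi_j=0$ and $t_j\to\infty$. Choose a uniform point $p\in\cM$ and a uniform orthonormal frame at $p$, and consider the random function
\begin{equation}\label{eq:local}
y\mapsto \phi_j(\exp_p(y/t_j)),\qquad y\in\R^d .
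\end{equation}
The laws of these functions are tight in $C^\infty(\R^d)$, and their limit points are called {\em local limits}. The conjecture is that in negative curvature the only local limit is $\Psi$.

We call a smooth real random field $u$ on $\R^d$ a {\em wave} if it is stationary and
$$
\Delta u+u=0,\qquad \E[u(0)^2]<\infty .
$$
Its covariance is the Fourier transform of a finite measure $\mu_u$ on $S$, the {\em spectral measure}. A wave is {\em ergodic} if its translation invariant events are trivial, and {\em isotropic} if its law is invariant under rotations. A {\em factor} of $u$ is a field obtained from $u$ by a measurable rule that commutes with translations. On every manifold, every local limit is an isotropic wave of variance at most one.

The covariance of a local limit is therefore always a multiple of $\psi$, and the mysterious part of the conjecture is that the limit should be {\em Gaussian}. The usual explanation is to postulate independent phases for the constituent plane waves. Some hypothesis is needed, since a finite sum of plane waves with a random shift is a non-Gaussian ergodic wave. Our principal result says that the only obstruction is low complexity.

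To measure complexity, write $Q_R=[0,R]^d$ and
$$
\langle f,f'\rangle_R=R^{-d}\int_{Q_R}ff'\,dx,\qquad \|f\|_R^2=\langle f,f\rangle_R .
$$
For a stationary field $F$ of finite variance, let $N(F;R,\varepsilon)$ be the least number of closed $\|\cdot\|_R$-balls of radius $\varepsilon$ whose union contains $F|_{Q_R}$ with probability at least $1-\varepsilon$. Every wave satisfies $\log N=O_\varepsilon(R^{d-1})$; see \eqref{eq:surface}. We say that $F$ has {\em zero entropy} if
$$
\log N(F;R,\varepsilon)=o(R^{d-1})\quad\text{as }R\to\infty,\text{ for every }\varepsilon>0,
$$
and {\em positive entropy} otherwise.

\begin{theorem}\label{thm:main}
Every ergodic wave $u$ has a decomposition
$$
u=g+w
$$
into two independent waves, both factors of $u$, such that
\begin{enumerate}[\rm(i)]
\item $g$ is a centred Gaussian field, and $\mu_g$ is absolutely continuous with respect to $\sigma$;
\item $w$ has zero entropy.
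\end{enumerate}
Properties {\rm(i)} and {\rm(ii)} determine $g$ and $w$ uniquely. The wave $u$ has positive entropy if and only if $g\neq0$.
\end{theorem}

Nothing is assumed about mixing, higher moments or symmetry. Nor does the entropy have to be close to maximal: an arbitrarily small positive amount produces an exactly Gaussian summand. For example, every bounded ergodic wave has zero entropy. The next result shows that Gaussian {\em upper bounds} are enough to remove the second summand.

\begin{theorem}\label{thm:subg}
Let $u$ be a wave, and suppose that for some $K<\infty$
\begin{equation}\label{eq:subg}
\E\exp\Big(\sum_j\alpha_ju(x_j)\Big)\le \exp\Big(K\var\sum_j\alpha_j\Psi(x_j)\Big)
\end{equation}
for all finite families $\alpha_j\in\R$, $x_j\in\R^d$. Then almost every ergodic component of $u$ is a centred Gaussian field.
\end{theorem}

\begin{corollary}\label{cor:char}
For an isotropic ergodic wave $u$ of unit variance the following are equivalent:
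\begin{enumerate}[\rm(a)]
\item $u$ is a random plane wave;
\item every non-zero wave which is a factor of $u$ has positive entropy;
\item $u$ satisfies \eqref{eq:subg} for some $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
Isotropy gives $\mu_u=\sigma$, so (a) holds as soon as $u$ is Gaussian. Hence (b) implies (a) by Theorem \ref{thm:main}, and (c) implies (a) by Theorem \ref{thm:subg}. Conversely, $\Psi$ satisfies \eqref{eq:subg} with $K=1/2$. By Lemma \ref{lem:product} below, a wave which is a factor of $\Psi$ is Gaussian with absolutely continuous spectral measure. By Theorem \ref{thm:main} it has positive entropy unless it vanishes.
\end{proof}

We give two applications on manifolds. The first says that much less than Berry's conjecture suffices for the nodal count to have the largest order permitted by Courant's theorem.

\begin{corollary}\label{cor:nodal}
Suppose that the functions \eqref{eq:local} converge in law to $u$, and that with positive probability the ergodic component of $u$ has positive entropy. Then for some $c>0$ and all large $j$, the function $\phi_j$ has at least $c\,t_j^d$ nodal domains and at least $c\,t_j^d$ non-degenerate local maxima.
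\end{corollary}

The second is a universality statement for band-limited functions with {\em dependent} coefficients. Here $(\phi_i)$ is an orthogonal basis of eigenfunctions of mean square one, and
$$
f_T=n_T^{-1/2}\sum_{T-\sqrt T\le t_i\le T}c_i\phi_i ,
$$
where $n_T$ is the number of terms and $c=(c_i)$ is a random vector whose law may depend on $T$. Local limits are formed as in \eqref{eq:local}, at scale $1/T$, with the frame independent of $c$.

\begin{corollary}\label{cor:band}
Suppose that $\E e^{\alpha\cdot c}\le e^{K|\alpha|^2}$ for all $\alpha\in\R^{n_T}$, with $K$ independent of $T$. Then every local limit of $f_T$ is a mixture of Gaussian waves. If in addition $c$ has identity covariance and $\var(Ac\cdot c)\le K\operatorname{tr}A^2$ for all symmetric matrices $A$, then the only local limit is $\Psi$.
\end{corollary}

We know of three earlier kinds of results in which Gaussianity is derived in a comparable way. Foia\c{s} and Str\u{a}til\u{a} \cite{FS} proved that an ergodic stationary sequence is Gaussian if its spectral measure is continuous and carried by a symmetrised Kronecker set. This is a strong form of arithmetic independence of the frequencies, which the sphere does not have. Bourgain \cite{Bourgain}, and then Buckley and Wigman \cite{BW}, obtained Gaussian limits for toral eigenfunctions from the scarcity of additive relations among lattice points. Backhausz and Szegedy \cite{BS} proved that the eigenvector processes on a regular tree which come from random regular graphs are Gaussian; they use an entropy inequality supplied by the randomness of the graph. Theorem \ref{thm:main} needs neither arithmetic nor a random geometry, and it applies to all ergodic waves.

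\subsection{Critical points}

Beliaev, Cammarota and Wigman \cite{BCW} observed that the critical points of the planar field $\Psi$ form a strikingly rigid pattern, and raised the problem of expressing this rigidity mathematically. They showed that repulsion is not the explanation: the two-point function has a positive limit on the diagonal (see also \cite{BCW2}). Theorem \ref{thm:main} leads to an answer, which turns out to apply to every observable of $\Psi$. The first step is a classification of couplings.

\begin{theorem}\label{thm:join}
Let $\Psi_1,\dots,\Psi_n$ be random plane waves whose joint law is stationary and ergodic. Then they are jointly Gaussian.
\end{theorem}

Call a functional of $\Psi$ {\em even} if it is unchanged by $\Psi\mapsto-\Psi$. We say that a random object {\em determines $\Psi$ up to sign} if every even functional of $\Psi$, and in particular every product $\Psi(x)\Psi(y)$, is a.s. a measurable function of that object.

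\begin{theorem}\label{thm:factor}
Up to null sets, exactly three sub-$\sigma$-algebras of the $\sigma$-algebra generated by $\Psi$ are invariant under all translations and rotations: the trivial one, the $\sigma$-algebra of even events, and the full one.
\end{theorem}

Thus a rule that respects Euclidean motions can forget the sign of the wave, or it can forget everything, but it cannot forget anything else.

\begin{theorem}\label{thm:crit}
\begin{enumerate}[\rm(i)]
\item For every bounded set $B\subset\R^d$, the positions of the critical points outside $B$ determine $\Psi$ up to sign. The same is true for every point process which is not a.s. empty and is obtained from $\Psi$ by a measurable rule commuting with translations and rotations.
\item Every a.s. non-empty random subset of the critical points which is jointly stationary with $\Psi$ determines $\Psi$ up to sign.
\end{enumerate}
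\end{theorem}

Part (i) applies, for instance, to the saddles alone, or to the maxima above an arbitrarily high level. In the plane it also applies to the midpoints of the pairs of critical points at distance less than $\rho$; such pairs exist for every $\rho>0$ by \cite{BCW}. In part (ii) one may keep each critical point independently with an arbitrarily small probability.

Following Ghosh and Peres \cite{GP}, a point process is called rigid if the configuration outside a bounded set determines the number of points inside. It is called maximally rigid if their positions are determined too. Maximal rigidity is known for processes with a spectral gap \cite{GL}, and for the zeros of some specially constructed Gaussian functions \cite{KN,LR}. By Theorem \ref{thm:crit}, the critical points of $\Psi$ are maximally rigid. This separates them from the two processes with which they are compared in \cite{BCW}: for the Poisson process the exterior determines nothing, and for the Ginibre process it determines only the number of points \cite{GP}.

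The closest precedent for Theorems \ref{thm:join} and \ref{thm:factor} is the work of Lema\'nczyk, Parreau and Thouvenot \cite{LPT} on Gaussian automorphisms whose ergodic self-joinings are Gaussian. They showed that automorphisms with simple spectrum have this property, and described their factors by compact groups. The random plane wave does not have simple spectrum, since all the convolution powers $\sigma^{*q}$, $q\ge 2$, are absolutely continuous in $\R^d$ and overlap.

\subsection{Outline of the proofs}

Given an ergodic wave $u$, we add an independent random plane wave and try to estimate the noise from the sum $Y=u+s\Psi$. The best estimator $\E[\Psi\mid Y]$ is again a wave. Two distinct unit spheres meet in a null set, so no non-linear expression in $\Psi$, and no product of $\Psi$ with a centred function of $u$, has spectral mass on $S$. The estimator is therefore {\em linear} in $\Psi$. Linear regression in Gaussian noise characterises Gaussian laws, and this produces $g$.

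The remainder $w$ can be recovered exactly from $Y$, however large $s$ is. Since $Y$ carries only $O(R^{d-1}/s^2)$ bits about $u$ on $Q_R$, the entropy of $w$ is zero. Random plane waves are orthogonal to all fields of zero entropy, which gives Theorem \ref{thm:join}. Theorems \ref{thm:factor} and \ref{thm:crit} follow by applying Theorem \ref{thm:join} to two copies of $\Psi$ that are conditionally independent given the observable.

Several ingredients are borrowed. Perturbing an eigenfunction process by an independent Gaussian wave is a step in \cite{BS}. Characterisations by linear regression are classical in finite dimensions \cite{KLR}. The volume argument in Lemma \ref{lem:cover} is the one used for the dual Sudakov inequality \cite[\S3.3]{LT}. Passing from joinings to factors is standard in ergodic theory, see \cite{LPT}, and the use of local limits to bound nodal counts from below comes from \cite{Ingremeau}.

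We do not prove Berry's conjecture: we cannot verify the entropy hypothesis for the eigenfunctions of a given chaotic manifold. We also do not classify the waves of zero entropy. They include all ergodic waves whose spectral measure is singular to $\sigma$, because $\mu_u=\mu_g+\mu_w$. We know of no non-zero ergodic example that is isotropic.

\begin{conjecture}
The random plane wave is the only isotropic ergodic wave of unit variance.
\end{conjecture}

We do not expect curvature alone to prove this, since quadratic exponential sums, whose frequencies lie on a parabola, have non-Gaussian limits \cite{CM}.

\section{The Gaussian part of a wave}

\subsection{On the spectral measures of stationary fields}

We work on standard probability spaces $\Omega$ with a measurable, measure preserving action of $\R^d$. The action induces a strongly continuous unitary group
$$
U_x=\int_{\R^d}e^{ik\cdot x}\,d\Pi(k)
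$$
on $L^2(\Omega)$, where $\Pi$ is a projection valued measure. We denote the norm and the inner product of $L^2(\Omega)$ by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. A variable $F\in L^2(\Omega)$ is identified with the stationary field $F(x)=U_xF$. Conditioning on a field always means conditioning on all its values.

The spectral measure of $F$ is $\mu_F(A)=\|\Pi(A)F\|^2$. For $a\in L^2(\mu_F)$ we write $a(D)F=\int a\,d\Pi\,F$; this variable has spectral measure $|a|^2\mu_F$. It is real if $F$ is real and $a$ is {\em Hermitian}, that is, $a(-k)=\overline{a(k)}$. We use the following standard facts.

A real $F$ is a wave if and only if $\Pi(S)F=F$. (A smooth version is obtained by convolving with a Schwartz function whose Fourier transform equals one near $S$.) The action is ergodic if and only if $\mu_F(\{0\})=0$ for all centred $F$. Conditional expectation on a translation invariant $\sigma$-algebra commutes with all $U_x$, and so with $\Pi$. In particular it maps waves to waves.

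Let $\Omega_\Psi$ be the canonical space of $\Psi$, and let $L^2(\Omega_\Psi)=\bigoplus_{q\ge0}\cH_q$ be its decomposition into Wiener chaoses \cite{Janson}. The space $\cH_q$ is identified with the symmetric kernels in $L^2(S^q,\sigma^{\otimes q})$. The operator $U_x$ multiplies a kernel by $e^{i(k_1+\dots+k_q)\cdot x}$, and rotations act on kernels by composition. Hence $\mu_F\ll\sigma^{*q}$ for $F\in\cH_q$. The first chaos consists of the variables $m(D)\Psi$ with $m\in L^2(\sigma)$.

\begin{lemma}\label{lem:product}
Let $\Omega$ be ergodic. Every wave on the product $\Omega\times\Omega_\Psi$ has the form
$$
v+m(D)\Psi,
$$
where $v$ is a wave on $\Omega$ and $m\in L^2(\sigma)$ is deterministic and Hermitian.
\end{lemma}

\begin{proof}
For $\xi\ne0$ the set $S\cap(S-\xi)$ lies in a hyperplane, so it is $\sigma$-null. Hence every finite measure $\nu$ on $\R^d$ satisfies
\begin{equation}\label{eq:transversal}
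(\nu*\sigma)(S)=\int\sigma(S-\xi)\,d\nu(\xi)=\nu(\{0\}).
\end{equation}
Let $F\in L^2(\Omega)$ and $G\in\cH_q$ with $q\ge1$. The spectral measure of $F\otimes G$ is
$$
\mu_F*\mu_G\ll\nu*\sigma,\qquad \nu=\mu_F*\sigma^{*(q-1)} .
$$
If $q\ge2$, then $\nu$ has no atoms. If $q=1$ and $F$ is centred, then $\nu(\{0\})=0$ by ergodicity. In both cases \eqref{eq:transversal} gives $\Pi(S)(F\otimes G)=0$. The range of $\Pi(S)$ is therefore contained in the orthogonal complement of these products, which is $(L^2(\Omega)\otimes1)\oplus(1\otimes\cH_1)$. Both summands are invariant under translations and complex conjugation, so the two components of a wave are waves.
\end{proof}

\subsection{Estimating a wave in Gaussian noise}

\begin{proposition}\label{prop:split}
Let $u$ be an ergodic wave and let $\Psi$ be an independent random plane wave. There are independent waves $g$ and $w$, both factors of $u$, with $u=g+w$ and with the following properties. The wave $g$ is centred Gaussian and $\mu_g\ll\sigma$. For every $s>0$, the wave $w$ is measurable with respect to the field $u+s\Psi$.
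\end{proposition}

\begin{proof}
Let $\Omega$ be the canonical space of $u$. We first treat $s=1$, and put $Y=u+\Psi$.

\medskip
\noindent{\bf The estimator.}
The variable $Z=\E[\Psi\mid Y]$ is a wave on $\Omega\times\Omega_\Psi$. By Lemma \ref{lem:product},
\begin{equation}\label{eq:Z}
Z=v+m(D)\Psi ,
\end{equation}
where $v$ is a factor of $u$. For a Borel set $A$ the variable $\Pi(A)Z$ is $Y$-measurable, so $\langle\Pi(A)Z,\Psi\rangle=\langle\Pi(A)Z,Z\rangle$. The two terms of \eqref{eq:Z} lie in orthogonal invariant subspaces, so this identity reads
$$
m\,\sigma=\mu_Z=\mu_v+|m|^2\sigma .
$$
Thus $m$ is real and even, $0\le m\le1$, and
\begin{equation}\label{eq:measures}
\mu_Z=m\,\sigma,\qquad \mu_v=m(1-m)\,\sigma .
\end{equation}

Next we show that $m$ can be inverted. Let $b=1/(m+\delta)$ with $\delta>0$. Since $b(D)Z=\E[b(D)\Psi\mid Y]$,
$$
\int b\,d\sigma=\langle b(D)\Psi,Y\rangle=\langle b(D)Z,Y\rangle
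\le\Big(\int b^2m\,d\sigma\Big)^{1/2}\|Y\|\le\Big(\int b\,d\sigma\Big)^{1/2}\|Y\| .
$$
Letting $\delta\to0$ we find that $m>0$ almost everywhere and
\begin{equation}\label{eq:inverse}
\int m^{-1}\,d\sigma\le\|Y\|^2 .
\end{equation}

\medskip
\noindent{\bf The two summands.}
By \eqref{eq:measures} and \eqref{eq:inverse} we may define the waves
$$
X=m^{-1}(D)Z,\qquad g=m^{-1}(D)v,\qquad w=u-g .
$$
Both $g$ and $w$ are factors of $u$, and $\mu_g=(m^{-1}-1)\sigma$. The wave $X$ is $Y$-measurable, and \eqref{eq:Z} gives $X=g+\Psi$. Hence $w=Y-X$ is $Y$-measurable as well. Moreover,
\begin{equation}\label{eq:regression}
\E[\Psi\mid Y]=m(D)X .
\end{equation}

\medskip
\noindent{\bf Gaussianity and independence.}
Let $a$ be a bounded Hermitian function supported in $\{m\ge\delta\}$ for some $\delta>0$, and let $W$ be a bounded function of the field $w$. Write $g_a=a(D)g$ and $\Psi_a=a(D)\Psi$. By \eqref{eq:regression},
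$$
\E[\Psi_{a/m}\mid Y]=a(D)X=g_a+\Psi_a .
$$
The variable $We^{it(g_a+\Psi_a)}$ is $Y$-measurable for each real $t$, and so
\begin{equation}\label{eq:orth}
\E\big[(\Psi_{a/m}-\Psi_a-g_a)\,We^{itg_a}e^{it\Psi_a}\big]=0 .
\end{equation}
The field $\Psi$ is independent of $(g,w)$. Gaussian integration by parts gives
$$
\E\big[(\Psi_{a/m}-\Psi_a)e^{it\Psi_a}\big]=itV\,\E e^{it\Psi_a},\qquad
V=\int(m^{-1}-1)|a|^2d\sigma=\int|a|^2d\mu_g .
$$
After division by $\E e^{it\Psi_a}\neq0$, equation \eqref{eq:orth} becomes
$\E[g_aWe^{itg_a}]=itV\,\E[We^{itg_a}]$. So the function $\theta(t)=\E[We^{itg_a}]$ solves $\theta'=-tV\theta$, and
$$
\E[We^{ig_a}]=\E[W]\,\exp\Big(-\frac12\int|a|^2d\mu_g\Big).
$$
Since $m>0$ almost everywhere, this extends by continuity to all Hermitian $a\in L^2(\mu_g)$. The choice $a(k)=\sum_j\alpha_je^{ik\cdot x_j}$ shows that $g$ is a centred Gaussian field independent of $w$.

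\medskip
\noindent{\bf Changing the noise level.}
Apply what we have proved to $u/s$. For each $s>0$ this gives a decomposition $u=g^s+w^s$ with the stated properties, except that $w^s$ is only known to be measurable with respect to $Y_s=u+s\Psi$ for this value of $s$. It remains to see that the decomposition does not depend on $s$.

Let $s<r$, and let $\Psi'$ be a further independent random plane wave. The pair $(u,Y_s+\sqrt{r^2-s^2}\,\Psi')$ has the law of $(u,Y_r)$, so $w^r$ is measurable with respect to $(Y_s,\Psi')$. As $\Psi'$ is independent of $(u,Y_s)$, we have $w^r=\E[w^r\mid Y_s,\Psi']=\E[w^r\mid Y_s]$. Thus $w^r$ is $Y_s$-measurable.

Now let $(g,w)$ be either $(g^s,w^s)$ or $(g^r,w^r)$, and write $\mu_g=\rho\,\sigma$. The field $Y_s$ generates the same $\sigma$-algebra as the pair $(w,g+s\Psi)$, and $w$ is independent of $(g,\Psi)$. Gaussian regression gives
$$
\E[\Psi\mid Y_s]=b(D)g+s\,b(D)\Psi,\qquad b=\frac{s}{s^2+\rho}>0 .
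$$
The left side is the same for both choices. Its component in $1\otimes\cH_1$ determines $b$, and its component in $L^2(\Omega)\otimes1$ then determines $g$. Hence $g^s=g^r$.
\end{proof}

\section{Entropy}

\subsection{On the information carried by a noisy wave}\label{sec:noise}

From now on $R\ge1$, and $C$ denotes constants that depend only on $d$. We use two Fourier estimates, which are proved in Appendix \ref{app}. The first is
\begin{equation}\label{eq:trace}
\var\langle\Psi,f\rangle_R\le CR^{1-d}\|f\|_R^2,\qquad f\in L^2(Q_R).
\end{equation}

For the second, let $\Psi_R$ be the continuous centred stationary Gaussian field of unit variance whose spectral density is
$$
p_R(k)=c_R\,R\,\big(1+R\,\big||k|-1\big|\big)^{-d-3}.
$$
The normalising constants $c_R$ are bounded above and away from zero. The measures $p_R(k)\,dk$ converge weakly to $\sigma$, so the finite dimensional distributions of $\Psi_R$ converge to those of $\Psi$. Let $\|\cdot\|_*$ be the Cameron--Martin norm of $\Psi_R$. Fix a real $\chi\in C_c^\infty(\R^d)$ equal to one on $[-1,2]^d$, and put $\chi_R(x)=\chi(x/R)$. Then every wave $u$, ergodic or not, satisfies
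\begin{equation}\label{eq:CM}
\E\|\chi_Ru\|_*^2\le CR^{d-1}\|u\|^2 .
\end{equation}

By a {\em local rule} we mean a functional $\Phi(f)=\Phi_0(f(z_1),\dots,f(z_n))$ with $\Phi_0$ bounded and continuous. Local rules are dense in $L^2$ of the law of any continuous field. To a local rule we attach the map
$$
\cD:C(\R^d)\to L^2(Q_R),\qquad (\cD f)(x)=\Phi(f(x+\cdot)).
$$
If $R\ge\max_j|z_j|$, then
\begin{equation}\label{eq:cutoff}
\cD(\chi_Ru+s\Psi_R)=\cD(u+s\Psi_R).
\end{equation}
Below, the fields $\Psi$ and $\Psi_R$ are independent of everything else.

\begin{lemma}\label{lem:cover}
Let $u$ be a wave and let $F$ be a real factor of $u$ of finite variance. Let $s>0$ and $0<\varepsilon<1$, and suppose that
$\|F-\E[F\mid u+s\Psi]\|^2<\varepsilon^3/16$.
Then for all large $R$
$$
\log N(F;R,\varepsilon)\le\log4+\frac{C\|u\|^2}{\varepsilon s^2}\,R^{d-1}.
$$
\end{lemma}

\begin{proof}
Choose a local rule with $\|F-\Phi(u+s\Psi)\|^2<\varepsilon^3/16$. For large $R$ the same inequality holds with $\Psi_R$ in place of $\Psi$. Put $h=\chi_Ru$. By \eqref{eq:cutoff} and stationarity,
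$$
\E\|F-\cD(h+s\Psi_R)\|_R^2<\varepsilon^3/16 .
$$
Call a realisation of $u$ {\em good} if
$$
\P\big(\|F-\cD(h+s\Psi_R)\|_R\le\varepsilon/2\,\big|\,u\big)\ge\frac12
\quad\text{and}\quad
\|h\|_*^2\le\Lambda:=\frac{2C\|u\|^2R^{d-1}}{\varepsilon}.
$$
By Markov's inequality and \eqref{eq:CM}, each condition fails with probability at most $\varepsilon/2$.

For fixed $h$ and a Borel set $A$, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
$$
\P(s\Psi_R\in A)\ge\P(h+s\Psi_R\in A)^2\exp(-\|h\|_*^2/s^2).
$$
So for each good realisation, the ball of radius $\varepsilon/2$ about $F|_{Q_R}$ has mass at least $\frac14e^{-\Lambda/s^2}$ under the law of $\cD(s\Psi_R)$. This law does not depend on the realisation. Hence a family of good values of $F|_{Q_R}$ at mutual distances greater than $\varepsilon$ has at most $4e^{\Lambda/s^2}$ members. The $\varepsilon$-balls about a maximal such family cover all good values.
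\end{proof}

The hypothesis of the lemma holds for every $F$ once $s$ is small: approximate $F$ by $\Phi(u)$, and note that $\Phi(u+s\Psi)\to\Phi(u)$ as $s\to0$. Consequently every factor $F$ of a wave which has finite variance satisfies
\begin{equation}\label{eq:surface}
\log N(F;R,\varepsilon)=O_{F,\varepsilon}(R^{d-1}).
\end{equation}

\begin{lemma}\label{lem:orth}
Let $g$ and $F$ be jointly stationary real fields of finite variance. Suppose that $g$ is a centred Gaussian wave with $\mu_g\ll\sigma$, and that $F$ has zero entropy. Then $\langle g,F\rangle=0$.
\end{lemma}

\begin{proof}
Write $\mu_g=\rho\,\sigma$. The Gaussian waves $\Pi(\{\rho\le L\})g$ converge to $g$ in $L^2$ as $L\to\infty$, so we may assume that $\rho\le L$.

Let $f_1,\dots,f_N$ be the centres of a cover with $N=N(F;R,\varepsilon)$. Let $M$ be the maximum of $|\langle g,f_i\rangle_R|/\|f_i\|_R$, with the convention $0/0=0$. By \eqref{eq:trace}, this is the largest absolute value of $N$ centred Gaussian variables of variance at most $CLR^{1-d}$. Therefore
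$$
\|M\|^2\le CLR^{1-d}\log(2N)\to0\qquad(R\to\infty).
$$
On an event of probability at least $1-\varepsilon$ we have $\|F-f_i\|_R\le\varepsilon$ for some $i$, and there
$$
|\langle g,F\rangle_R|\le\varepsilon\|g\|_R+M(\|F\|_R+\varepsilon).
$$
By stationarity $\langle g,F\rangle=\E\langle g,F\rangle_R$. It follows that
$$
|\langle g,F\rangle|\le\varepsilon\|g\|+\|M\|\,(\|F\|+\varepsilon)+\sup_{\P(A)\le\varepsilon}\E\big[1_A|g(0)F(0)|\big].
$$
Let $R\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Take $g$ and $w$ from Proposition \ref{prop:split}. For every $s>0$ we have $\E[w\mid u+s\Psi]=w$, so Lemma \ref{lem:cover} gives
$$
\limsup_{R\to\infty}R^{1-d}\log N(w;R,\varepsilon)\le\frac{C\|u\|^2}{\varepsilon s^2}.
$$
Letting $s\to\infty$ shows that $w$ has zero entropy.

Let $u=g'+w'$ be another decomposition satisfying (i) and (ii). By Lemma \ref{lem:orth}, both $g$ and $g'$ are orthogonal to both $w$ and $w'$. So $g-g'=w'-w$ is orthogonal to itself, and vanishes.

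Finally, if $g=0$ then $u=w$ has zero entropy. Conversely, if $u$ has zero entropy, then $u=0+u$ satisfies (i) and (ii), and $g=0$ by uniqueness. \qed

\subsection{Proof of Theorem \ref{thm:subg}}

Let $A$ be a translation invariant event for $u$ with $\P(A)>0$, and write $\E_A$ for expectation conditioned on $A$. Under this conditioning $u$ is still a wave. Fix $s>0$ and a local rule with $|\Phi|\le1$.

By approximation in $L^2$ and Fatou's lemma, \eqref{eq:subg} extends from finite sums to the integrals $\langle u,f\rangle_R$. Apply it with $f=s^{-1}R^{d-1}\cD(s\Psi_R)$, which is independent of $u$. Using \eqref{eq:trace} we get
\begin{equation}\label{eq:expmoment}
\E_A\exp\Big(\frac{R^{d-1}}{s}\langle u,\cD(s\Psi_R)\rangle_R\Big)\le\frac1{\P(A)}\exp\Big(\frac{CKR^{d-1}}{s^2}\Big).
\end{equation}
Conditionally on $A$, the law of $(u,\chi_Ru+s\Psi_R)$ has relative entropy $\E_A\|\chi_Ru\|_*^2/(2s^2)$ with respect to the law of $(u,s\Psi_R)$. Recall the entropy inequality $\int G\,d\nu'\le H(\nu'\,|\,\nu)+\log\int e^G d\nu$, where $H$ is the relative entropy. Together with \eqref{eq:CM}, \eqref{eq:cutoff}, \eqref{eq:expmoment} and stationarity, it gives for large $R$
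$$
\frac{R^{d-1}}{s}\,\E_A\big[u(0)\Phi(u+s\Psi_R)\big]\le\frac{CR^{d-1}}{s^2}\big(\E_A[u(0)^2]+K\big)+\log\frac1{\P(A)} .
$$
As $R\to\infty$ the last term becomes negligible, and we obtain
\begin{equation}\label{eq:noestimate}
\E_A\big[u(0)\Phi(u+s\Psi)\big]\le\frac Cs\big(\E_A[u(0)^2]+K\big).
\end{equation}

Since $A$ is an arbitrary invariant event, \eqref{eq:noestimate} holds for almost every ergodic component, with the expectation in that component in place of $\E_A$. We can require this simultaneously for all integers $s\ge1$ and for a countable family of local rules. We choose the family with rational points $z_j$, and with the functions $\Phi_0$ locally uniformly dense among the continuous functions bounded by one.

Fix such a component, and decompose it as $g+w$ by Proposition \ref{prop:split}. For each $s$, the variable $\operatorname{sign}w(0)$ is measurable with respect to $u+s\Psi$. It is therefore an $L^2$ limit of variables $\Phi(u+s\Psi)$ from our family. As $g$ is centred and independent of $w$, we get in this component
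$$
\E|w(0)|=\E[u(0)\operatorname{sign}w(0)]\le\frac Cs\big(\E[u(0)^2]+K\big).
$$
Letting $s\to\infty$ gives $w=0$. \qed

\subsection{Proof of Corollary \ref{cor:nodal}}

The radial function $\psi$ has a non-degenerate maximum at the origin, and it is negative on the boundary of some closed ball $\bar B_r$. Let $\mathcal O$ be the set of $f\in C^2(\bar B_r)$ which are negative on the boundary and have a positive non-degenerate local maximum inside. This is an open cone containing $\psi$.

Consider an ergodic component $g+w$ with $g\ne0$. The support of the law of $g$ in $C^2(\bar B_r)$ is the intersection of the kernels of the continuous linear functionals $\ell$ with $\var\ell(g)=0$. For such an $\ell$, the real analytic function $k\mapsto\ell(e^{ik\cdot x})$ vanishes $\mu_g$-almost everywhere. So it vanishes on a subset of $S$ of positive measure, and hence on all of $S$. Integrating over $S$ gives $\ell(\psi)=0$. Thus every multiple $\lambda\psi$ is in the support.

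For each realisation of $w$ we have $\lambda\psi+w\in\mathcal O$ when $\lambda$ is large. By independence, $\P(g+w\in\mathcal O)>0$. Averaging over the components gives $\P(u\in\mathcal O)>0$.

As $\mathcal O$ is open, the function \eqref{eq:local} belongs to $\mathcal O$ with probability bounded below for large $j$. So for a fixed positive proportion of the points $p\in\cM$, the ball of radius $r/t_j$ about $p$ contains a whole nodal domain and a non-degenerate local maximum of $\phi_j$. Each nodal domain or maximum accounts for a set of points $p$ of volume $O(t_j^{-d})$, and the corollary follows. \qed

\subsection{Proof of Corollary \ref{cor:band}}

Let $u_T(y)=f_T(\exp_p(y/T))$. Suppose for a moment that the $c_i$ are independent standard Gaussians. Then, by H\"ormander's local Weyl law \cite{Hormander}, the covariance of $u_T$ given the frame converges to $\psi$ locally with all derivatives, uniformly in the frame.

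For general $c$, the hypothesis bounds the second moment and the exponential moment of every linear functional of $u_T$ in terms of its variance in the Gaussian case. Hence the laws of $u_T$ are tight in $C^\infty(\R^d)$, and every limit $u$ solves $\Delta u+u=0$ and satisfies \eqref{eq:subg}. The limit is stationary for the same reason as in the deterministic case: parallel transport along geodesics preserves the uniform measure on frames. The first claim now follows from Theorem \ref{thm:subg}.

For the second claim fix $z\in\R^d$, and put $q_R(f)=\langle f,f(\cdot+z)\rangle_R$. Given the frame, $q_R(u_T)$ is a quadratic form in $c$. It has the same mean as in the Gaussian case, and at most $K/2$ times the variance. Letting $T\to\infty$ gives
$$
\E|q_R(u)-\psi(z)|^2\le\frac K2\var q_R(\Psi).
$$
The right side tends to zero as $R\to\infty$, since $\Psi$ is ergodic. By the ergodic theorem, almost every component of $u$ has covariance $\psi$. Being Gaussian, it is a random plane wave. \qed

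\section{Couplings, factors and critical points}

\subsection{On conditionally independent copies}\label{sec:copies}

Let $\cA$ be a translation invariant $\sigma$-algebra on a space carrying $\Psi$. Let $\Psi'$ be a copy of $\Psi$ which is conditionally independent of it given $\cA$. In other words, the law of the pair is defined by
\begin{equation}\label{eq:relative}
\E[F(\Psi)G(\Psi')]=\E\big[\E[F(\Psi)\mid\cA]\;\E[G(\Psi)\mid\cA]\big].
\end{equation}
The pair $(\Psi,\Psi')$ is stationary. For real $F\in L^2(\Omega_\Psi)$, formula \eqref{eq:relative} gives
$$
\|F(\Psi)-F(\Psi')\|^2=2\,\|F(\Psi)-\E[F(\Psi)\mid\cA]\|^2 .
$$
So $F(\Psi)$ is $\cA$-measurable if and only if $F(\Psi)=F(\Psi')$ a.s. In particular, if $\Psi'\in\{\Psi,-\Psi\}$ a.s., then $\cA$ determines $\Psi$ up to sign.

The pair need not be ergodic. However, the law of $\Psi$ is ergodic, so in almost every ergodic component of the pair both fields are still random plane waves.

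\subsection{Proof of Theorem \ref{thm:join}}

Consider a finite real linear combination $u=\sum_{j,l}\alpha_{jl}\Psi_j(x_l+\cdot)$. It is an ergodic wave, so $u=g+w$ as in Theorem \ref{thm:main}. By Lemma \ref{lem:orth}, the wave $w$ is orthogonal to $g$ and to each $\Psi_j(x_l+\cdot)$. Hence $\|w\|^2=\langle u-g,w\rangle=0$. So $u(0)$ is Gaussian for every such combination, which is the claim. \qed

\medskip

We record the form this takes for two fields $\Psi,\Psi'$. Gaussian regression gives
\begin{equation}\label{eq:coupling}
\Psi'=m(D)\Psi+g_0 ,
\end{equation}
where $m$ is Hermitian, $|m|\le1$, and $g_0$ is a Gaussian wave independent of $\Psi$ with spectral measure $(1-|m|^2)\sigma$. Let $F\in L^2(\Omega_\Psi)$ have chaos kernels $F_q$. By Mehler's formula \cite[Chapter 4]{Janson}, the kernels of $\E[F(\Psi')\mid\Psi]$ are
\begin{equation}\label{eq:mehler}
m(k_1)\cdots m(k_q)\,F_q(k_1,\dots,k_q).
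\end{equation}

\subsection{Proof of Theorem \ref{thm:factor}}

The three $\sigma$-algebras in the statement are clearly invariant. Let $\cA$ be any non-trivial invariant one. Choose a real $\cA$-measurable $F\in L^2(\Omega_\Psi)$ and $q\ge1$ with $F_q\ne0$. If $\cA$ contains an event which is not even, we can and do choose $q$ odd. Let $E=\{F_q\ne0\}\subset S^q$, and let $\Gamma$ be a countable dense subgroup of $SO(d)$.

Take $(\Psi,\Psi')$ as in Section \ref{sec:copies}. Every rotation of $F$ is $\cA$-measurable. So in almost every ergodic component of the pair, each rotation of $F$ by an element of $\Gamma$ takes the same value at $\Psi$ and at $\Psi'$. Fix such a component. It has the form \eqref{eq:coupling}, and \eqref{eq:mehler} gives
\begin{equation}\label{eq:product}
m(\gamma k_1)\cdots m(\gamma k_q)=1\qquad\text{for a.e. }(k_1,\dots,k_q)\in E\text{ and all }\gamma\in\Gamma .
\end{equation}

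We claim that $m$ is constant. By Fubini's theorem we can fix $k_2,\dots,k_q$ so that \eqref{eq:product} holds for all $\gamma\in\Gamma$ and all $k_1$ in a set $A$ with $\sigma(A)>0$. Then $m$ takes a constant value $m_\gamma$ on each set $\gamma A$. The function $\gamma\mapsto\sigma(A\cap\gamma A)$ is continuous on $SO(d)$, so it is positive on a neighbourhood $V$ of the identity. Hence $m_\gamma=m_{\gamma'}$ whenever $\gamma^{-1}\gamma'\in V$.

As $SO(d)$ is connected and $\Gamma$ is dense, any two elements of $\Gamma$ are joined by a chain of such steps inside $\Gamma$. So all the $m_\gamma$ are equal. The set $\bigcup_{\gamma\in\Gamma}\gamma A$ is invariant under $\Gamma$, and by continuity it is invariant under $SO(d)$ up to null sets. It therefore has full measure, which proves the claim.

A constant Hermitian function is real, and $m^q=1$ by \eqref{eq:product}. So $m=\pm1$, the term $g_0$ in \eqref{eq:coupling} vanishes, and $\Psi'=m\Psi$. This holds in almost every component, so by Section \ref{sec:copies} the $\sigma$-algebra $\cA$ contains all even events. If it contains any other event, then $q$ is odd and $m=1$ in almost every component. In that case $\Psi'=\Psi$ a.s., and $\cA$ is the full $\sigma$-algebra. \qed

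\subsection{Proof of Theorem \ref{thm:crit}}

\noindent{\bf Part (i).}
By the Kac--Rice formula the critical points have finite positive intensity, so it is enough to treat a general point process $\cX$ as in the statement. The $\sigma$-algebra generated by $\cX$ is invariant under translations and rotations. It is non-trivial, because a deterministic, locally finite, translation invariant set is empty. By Theorem \ref{thm:factor}, $\cX$ determines $\Psi$ up to sign.

It remains to show that $\cX\setminus Q$ determines $\cX\cap Q$ for every cube $Q$, and by stationarity we may take $Q=[0,L)^d$. This is the classical argument that a process without entropy per unit volume is predictable. Let $F$ be the indicator of an event determined by $\cX\cap Q$, so that $F(x)$ is determined by $\cX\cap(x+Q)$. Let $\eta$ be the conditional Shannon entropy of $F(0)$ given all the $F(z)$ with $z\in L\Z^d\setminus\{0\}$. It suffices to prove that $\eta=0$.

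Take $\varepsilon<1/10$ and $R=nL$. Let $f$ be the centre nearest to $F|_{Q_R}$ in a cover of size $N=N(F;R,\varepsilon)$. Guess that $F(x)=1$ exactly when $f(x)>1/2$. The probability of a wrong guess, averaged over $x\in Q_R$, is at most $\varepsilon+4\varepsilon^2\le5\varepsilon$. So for some $y\in Q$, the same bound holds for the average over the grid $y+L\{0,\dots,n-1\}^d$.

Let $H_2$ be the binary entropy function. By Fano's inequality and concavity, the $n^d$ values of $F$ on this grid have joint entropy at most $\log N+n^dH_2(5\varepsilon)$. By the chain rule and stationarity, their joint entropy is at least $n^d\eta$. Using \eqref{eq:surface} we get
$$
\eta\le H_2(5\varepsilon)+O(1/n).
$$
Letting $n\to\infty$ and then $\varepsilon\to0$ gives $\eta=0$.

\medskip
\noindent{\bf Part (ii).}
Let $\cA$ be generated by the given subset, and take $(\Psi,\Psi')$ as in Section \ref{sec:copies}. Every point of the subset is critical for both fields. So in almost every ergodic component of the pair, the two fields a.s. have a common critical point. Fix such a component, and write it in the form \eqref{eq:coupling}.

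By Bulinskaya's lemma \cite[Proposition 6.11]{AW}, a smooth stationary Gaussian field from $\R^d$ to $\R^{d+1}$ with a non-degenerate one-point distribution a.s. has no zeros. Hence the covariance matrix of $(\nabla\Psi(0),\nabla\Psi'(0))$ has rank at most $d$. The vector $\nabla\Psi(0)$ is non-degenerate, so $\nabla\Psi'(0)=M\nabla\Psi(0)$ for a deterministic real matrix $M$.

Comparing with \eqref{eq:coupling}, we find that $\nabla g_0=0$, and so $g_0=-\Delta g_0=0$. We also find that $m(k)k=Mk$ for almost every $k\in S$. Thus almost every vector is an eigenvector of $M$, which forces $M$ to be scalar. So $m$ is a real constant, and $|m|=1$ because $g_0=0$. Therefore $\Psi'=\pm\Psi$ in almost every component, and Section \ref{sec:copies} completes the proof. \qed

\appendix

\section{Two Fourier estimates}\label{app}

We write $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$. Then $\hat\chi_R(k)=R^d\hat\chi(Rk)$, and $\hat\chi$ decays faster than any power.

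\subsection{Proof of \eqref{eq:trace}}

This is the classical $L^2$ trace estimate for the sphere. Extend $f$ by zero outside $Q_R$. Since $f=\chi_Rf$ and $\|\hat\chi_R\|_{L^1}=\|\hat\chi\|_{L^1}$, the Cauchy--Schwarz inequality gives $|\hat f|^2\le C\,|\hat\chi_R|*|\hat f|^2$. Every ball of radius $r$ has $\sigma$-measure at most $Cr^{d-1}$, so
$$
\sup_{\xi\in\R^d}\int|\hat\chi_R(k-\xi)|\,d\sigma(k)\le CR .
$$
By Plancherel's theorem,
$$
\var\langle\Psi,f\rangle_R=R^{-2d}\int|\hat f|^2d\sigma\le CR^{1-2d}\int_{Q_R}f^2dx=CR^{1-d}\|f\|_R^2 .
$$

\subsection{Proof of \eqref{eq:CM}}

The Cameron--Martin norm of a stationary Gaussian field with spectral density $p_R$ is given by $\|h\|_*^2=(2\pi)^{-2d}\int|\hat h|^2p_R^{-1}dk$. For $h=\chi_Ru$ we have
$$
\E|\hat h(k)|^2=\int_S|\hat\chi_R(k-\xi)|^2\,d\mu_u(\xi).
$$
If $\xi\in S$, then $\big||k|-1\big|\le|k-\xi|$, and so $p_R(k)^{-1}\le CR^{-1}(1+R|k-\xi|)^{d+3}$. The measure $\mu_u$ has total mass $\|u\|^2$. Therefore
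$$
\E\|h\|_*^2\le\frac{C\|u\|^2}{R}\int(1+R|k|)^{d+3}\,|\hat\chi_R(k)|^2\,dk\le CR^{d-1}\|u\|^2 .
$$

\end{document}
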